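\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\def\d{\delta}
\def\l{\langle}
\def\r{\rangle}
\def\ep{\varepsilon}
\def\D{\mathcal D}
\def\EE{\mathbb E}
\def\RR{\mathbb R}

\begin{document}

\title[Pure greedy algorithms in Banach spaces]{Convergence and divergence of pure greedy algorithms in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the $X$-greedy algorithm and the dual greedy algorithm, the two direct extensions of matching pursuit to a Banach space $X$. Temlyakov asked for which spaces they converge with every dictionary and every target. For each algorithm we give an integral condition on the norm which is sufficient for convergence, and we prove that it is also necessary when $X=\ell_p(Z)$. It follows that the $X$-greedy algorithm can fail to converge in $\ell_p$ and in $L_p$ for every $p\in(1,\infty)$ other than $2$. It also follows that the dual greedy algorithm can fail to converge in a uniformly convex space whose modulus of smoothness has power type $2$, which disproves a conjecture of Temlyakov. The sufficiency proofs treat both algorithms as mirror descent methods for an ill-posed linear system.
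\end{abstract}

\maketitle

\section{\bf Introduction}

Greedy algorithms build sparse approximations one term at a time. Under the names of projection pursuit, matching pursuit and boosting they are standard tools in statistics and signal processing (\cite{J1987,MZ1993,ZY2005}). This paper studies whether their simplest versions converge in Banach spaces.

Let $X$ be a real Banach space and let $\D=-\D$ be a dictionary, that is, a set of unit vectors with dense linear span. Given $f\in X$, a pure greedy algorithm produces the residuals
\begin{align}\label{pga}
x_0=f,\qquad x_{n+1}=x_n-s_ng_n,\qquad s_n\in\arg\min_{s\in\RR}\|x_n-sg_n\|,
\end{align}
with $g_n\in\D$. The \emph{$X$-greedy algorithm} selects the $g_n$ that makes $\|x_{n+1}\|$ smallest. The \emph{dual greedy algorithm} selects the $g_n$ at which the norming functional of $x_n$ is largest. In a Hilbert space the two rules agree, and Jones \cite{J1987} proved that $x_n\to0$.

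Temlyakov posed the problems of characterizing the spaces in which each algorithm converges for all $\D$ and $f$. He also conjectured that the dual greedy algorithm converges whenever the modulus of smoothness of $X$ has power type; see \cite{T2003,T2011}. Livshits \cite{L2003} constructed a special smooth space in which the $X$-greedy algorithm fails. Ganichev and Kalton \cite{GK2003,GK2009} proved that the dual greedy algorithm converges under their property $\Gamma$, which holds in $L_p$ for $1<p<\infty$. For the $X$-greedy algorithm, weak convergence is known in a class of spaces containing $\ell_p$ \cite{DKSTW2008}, and there are results for initial segments of the Haar basis of $L_p$ \cite{DOSZ2010}. Convergence is known much more generally for variants which recompute earlier coefficients or restrict the step-sizes (\cite{T2011,ZY2005}), but these variants are not of the form (\ref{pga}). To our knowledge, both the conjecture and the question of norm convergence of the $X$-greedy algorithm in $\ell_p$ and $L_p$ have remained open.

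We answer both questions negatively, as consequences of two exact criteria. We attach to the norm two functions $B_X(\d)$ and $G_X(\d)$. The first measures how much the curvature in a fixed direction can vary from point to point, and the second measures the asymmetry of the Bregman distance. We prove that the $X$-greedy algorithm, and in uniformly smooth spaces the dual greedy algorithm, converge if, respectively,
$$
\int_0^1\frac{d\d}{\d B_X(\d)}=\infty\qquad\mbox{and}\qquad\int_0^1\frac{d\d}{\d G_X(\d)}=\infty .
$$
We then prove that these conditions are necessary when $X=\ell_p(Z)$. This solves the two characterization problems within that class, with $Z$ arbitrary for the first and uniformly smooth for the second. For other spaces we do not claim necessity.

Our starting point is the analysis of stochastic mirror descent by Jin, Lu and Zhang \cite{JLZ2023}. They identify that method with coordinate descent on a dual objective. They also prove convergence when this objective has no minimizer, by testing all earlier increments at an index where the residual is the smallest so far. Earlier forms of this device appear in \cite{J1987,HNS1995}. We apply it to (\ref{pga}) at every residual level $\d$ and integrate over $\d$, which produces the conditions above. The counterexamples show that this argument loses nothing. They borrow two known ideas: a vector can be turned at little cost by many small steps (\cite{H2004,KM2014}), and a dictionary can be built around a prescribed trajectory (\cite{LT2003}). The new ingredient is a mechanism which forces the greedy rule to follow that trajectory.

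Section \ref{sect2} introduces the functions $B_X$ and $G_X$ and describes the methods. Section \ref{sect3} proves sufficiency and Section \ref{sect4} proves necessity. Section \ref{sect5} applies the criteria to concrete spaces.

\section{\bf The methods}\label{sect2}

\subsection{Preliminaries}

All Banach spaces are real and nonzero. Fix $1<p<\infty$, let $p'=p/(p-1)$, and put $F(x)=\|x\|^p/p$. By the Hahn--Banach theorem we can fix a map $J:X\to X^*$ with
$$
\l Jx,x\r=\|x\|^p,\qquad\|Jx\|=\|x\|^{p-1},\qquad J(sx)=\operatorname{sign}(s)|s|^{p-1}Jx .
$$
Then $Jx$ is a subgradient of $F$ at $x$. If $X$ is smooth, $J$ is the G\^ateaux derivative of $F$. If $X$ is uniformly smooth, $J$ is uniformly continuous on bounded sets \cite{C1990}. We use the Bregman distance and the second difference
\begin{align*}
D(a,b)&:=F(a)-F(b)-\l Jb,a-b\r\ge0,\\
\Phi(y,w)&:=F(y+w)+F(y-w)-2F(y)=D(y+w,y)+D(y-w,y).
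\end{align*}
Both are homogeneous of degree $p$. The function $s\mapsto\Phi(y,sw)$ is even and convex, and hence nondecreasing in $|s|$. The gain of a line search from $x$ along $g$ is
\begin{align}\label{gain}
\Delta(x;g):=F(x)-\min_sF(x-sg)=\max_s\left\{s\l Jx,g\r-D(x-sg,x)\right\}.
\end{align}
It depends only on the line spanned by $g$, and it vanishes if $\l Jx,g\r=0$.

On an $\ell_p$-sum $(\bigoplus_jZ_j)_p$ we let $J$ act coordinatewise, so that $F$, $D$ and $\Phi$ are sums of nonnegative contributions of the coordinates. Suppose that $x$ vanishes in a coordinate where $g$ has norm $\ep^{1/p}>0$. Then $D(x-sg,x)\ge\ep|s|^p/p$, and (\ref{gain}) gives
\begin{align}\label{fresh}
\Delta(x;g)\le\frac{\ep}{p'}\left(\frac{|\l Jx,g\r|}{\ep}\right)^{p'}.
\end{align}
We write $\ell_p(Z)$ for the $\ell_p$-sum of a sequence of copies of $Z$. It is uniformly smooth when $Z$ is.

For $\d>0$ let $B_X(\d)$ be the least $B\ge1$ such that
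\begin{align}\label{defB}
\Phi(y',w/B)\le\Phi(y,w)+\d\qquad\mbox{for all }\|y\|,\|y'\|\le1,\ w\in X.
\end{align}
For smooth $X$ let $G_X(\d)$ be the least $G\ge1$ such that
\begin{align}\label{defG}
\l Ja-Jb,a-b\r\le G\,D(a,b)+\d\|a-b\|\qquad\mbox{for all }\|a\|,\|b\|\le1.
\end{align}
The value is $\infty$ if no such constant exists. Both functions are nonincreasing, and both depend on $p$. In a Hilbert space with $p=2$ we have $B_X=1$ and $G_X\le2$. Boundedness of $G_X$ is a condition of the same type as property $\Gamma$ in \cite{GK2003}. The relevant property of a nonincreasing function $A:(0,1]\to[1,\infty]$ will be
\begin{align}\label{dini}
\int_0^1\frac{d\d}{\d A(\d)}=\infty .
\end{align}
It forces $A$ to be finite everywhere.

\begin{lemma}\label{lem:sum}
If $X=(\bigoplus_jZ_j)_p$, then $B_X(2\d)\le\sup_jB_{Z_j}(\d)$. If the $Z_j$ are smooth, then also $G_X(2\d)\le\sup_jG_{Z_j}(\d)$.
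\end{lemma}

\begin{proof}
Let $B=\sup_jB_{Z_j}(\d)<\infty$. Given $y,y'$ in the unit ball of $X$, put $\mu_j=\max\{\|y_j\|,\|y_j'\|\}$, so that $\sum_j\mu_j^p\le2$. By homogeneity
$$
\Phi(y_j',w_j/B)\le\Phi(y_j,w_j)+\d\mu_j^p,
$$
and summation gives the first claim. For the second put $\mu_j=\max\{\|a_j\|,\|b_j\|\}$. The error term in coordinate $j$ is then $\d\mu_j^{p-1}\|a_j-b_j\|$. By H\"older's inequality these terms add up to at most $2\d\|a-b\|$.
\end{proof}

\subsection{Description of the methods}

A best element of $\D$ need not exist, so we allow a weakness parameter.

\begin{algorithm}\label{alg}
Fix $0<\kappa\le1$ and one of the rules
\begin{enumerate}
\item[(X)] $\Delta(x_n;g_n)\ge\kappa\sup_{g\in\D}\Delta(x_n;g)$;
\item[(D)] $\l Jx_n,g_n\r\ge\kappa\sup_{g\in\D}\l Jx_n,g\r$, where $X$ is smooth.
\end{enumerate}
Start from $x_0=f$. For $n\ge0$ select $g_n\in\D$ by that rule and compute $x_{n+1}$ from (\ref{pga}).
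\end{algorithm}

For $\kappa=1$ these are the $X$-greedy and dual greedy algorithms, which do not depend on $p$. We say that the algorithm \emph{converges in $X$} if $x_n\to0$ for every $\D$, every $f$ and every admissible sequence of choices. We write
$$
\Delta_n:=F(x_n)-F(x_{n+1})=\Delta(x_n;g_n),\qquad\mbox{so that}\quad\sum_n\Delta_n\le F(f).
$$

To see the connection with \cite{JLZ2023}, put $x_n^*=Jx_n$. Then
$$
x_n^*\in\arg\min_{x^*\in X^*}\left\{\|x^*\|^{p'}/p'-\l x^*,x_n\r\right\},\qquad x_{n+1}=x_n-s_ng_n .
$$
This is mirror descent in $X^*$ for the system $\l x^*,g\r=0$, $g\in\D$, using one equation per step. Its dual objective is $\lambda\mapsto F(f-\sum_g\lambda_gg)$, which in general has no minimizer. The difficulty in our setting is that the step-sizes come from an exact line search, and can be long even when $\Delta_n$ is small.

\section{\bf Convergence}\label{sect3}

By scaling we may assume in this section that $\|f\|\le1$, so that $\|x_n\|\le1$ for all $n$. Both convergence theorems rest on the following form of the smallest-residual argument.

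\begin{lemma}\label{lem:record}
Let $A$ satisfy (\ref{dini}), let $C,\nu>0$, and let $r_0,r_1,\ldots$ be nonnegative numbers. Suppose that for every $\d\in(0,1]$ there is a first index $n$ with $r_n\le\d$, and that for this index
\begin{align}\label{test}
|\l Jx_n,g\r|\le CA(\d)\d^\nu,\qquad|\l Jx_n,x_k-x_{k+1}\r|\le CA(\d)\left(\frac{\d}{r_k}\right)^{\nu}\Delta_k
\end{align}
for all $g\in\D$ and $k<n$. Then the residuals tend to $0$.
\end{lemma}

\begin{proof}
Let $S(\d)=\d^\nu+\sum_{k:\,r_k>\d}(\d/r_k)^\nu\Delta_k$. Termwise integration gives
$$
\int_0^1S(\d)\,\frac{d\d}{\d}\le\frac1\nu\Big(1+\sum_k\Delta_k\Big)<\infty .
$$
By (\ref{dini}) we must therefore have $\inf_\d A(\d)S(\d)=0$.

Let $\tilde f$ be a finite linear combination of elements of $\D$, and let $L$ be the sum of the absolute values of its coefficients. For the index $n$ belonging to $\d$,
\begin{align*}
\|x_n\|^p&=\l Jx_n,f-\tilde f\r+\l Jx_n,\tilde f\r-\sum_{k<n}\l Jx_n,x_k-x_{k+1}\r\\
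&\le\|f-\tilde f\|+C(1+L)A(\d)S(\d).
\end{align*}
The norms of the residuals are nonincreasing, so $\lim_m\|x_m\|^p\le\|f-\tilde f\|$. The right side can be made arbitrarily small.
\end{proof}

\begin{theorem}\label{thm:X}
If $B_X$ satisfies (\ref{dini}), then Algorithm \ref{alg} with rule \emph{(X)} converges in $X$.
\end{theorem}

\begin{proof}
Take $r_k=\Delta_k$. Fix $\d\in(0,1]$, let $n$ be the first index with $\Delta_n\le\d$, and put $B=B_X(\d)$. Suppose that $w$ is a multiple of an element of $\D$ and that $\Phi(y,w)\le\d$ for some $y$ in the unit ball. By (\ref{gain}) with $s=\pm1/B$, rule (X) and (\ref{defB}),
\begin{align}\label{key}
|\l Jx_n,w\r|\le B\big(\Delta(x_n;w)+\Phi(x_n,w/B)\big)\le(\kappa^{-1}+2)B\d .
\end{align}
For $g\in\D$ we can take $y=0$ and $w=(\d/2)^{1/p}g$. This gives the first estimate in (\ref{test}) with $A=B_X$, $\nu=1/p'$ and $C=2(\kappa^{-1}+2)$.

For $k<n$ let $\bar x=(x_k+x_{k+1})/2$. The line search gives $F(\bar x)\ge F(x_{k+1})$, and hence
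$$
\Phi\big(\bar x,(x_k-x_{k+1})/2\big)=F(x_k)+F(x_{k+1})-2F(\bar x)\le\Delta_k .
$$
With $\lambda=(\d/\Delta_k)^{1/p}<1$ we can thus use (\ref{key}) for $y=\lambda\bar x$ and $w=\lambda(x_k-x_{k+1})/2$. We obtain
$$
|\l Jx_n,x_k-x_{k+1}\r|\le CB\d/\lambda=CB(\d/\Delta_k)^{1/p'}\Delta_k .
$$
Lemma \ref{lem:record} now applies.
\end{proof}

\begin{theorem}\label{thm:D}
If $X$ is uniformly smooth and $G_X$ satisfies (\ref{dini}), then Algorithm \ref{alg} with rule \emph{(D)} converges in $X$.
\end{theorem}

\begin{proof}
Take $r_k=\frac\kappa2\sup_{g\in\D}\l Jx_k,g\r$ and fix $\d\in(0,1]$. The line search gives $\l Jx_{k+1},g_k\r=0$, so $D(x_k,x_{k+1})=\Delta_k$. If $r_k>\d$, then $s_k>0$, and (\ref{defG}) yields
$$
2r_ks_k\le\l Jx_k-Jx_{k+1},x_k-x_{k+1}\r\le G_X(\d)\Delta_k+r_ks_k .
$$
Thus $s_k\le G_X(\d)\Delta_k/r_k$.

If $r_k>\d$ held for all $k$, we would have $s_k\to0$ while $\l Jx_k-Jx_{k+1},g_k\r>2\d$. This contradicts the uniform continuity of $J$. So there is a first $n$ with $r_n\le\d$, and $|\l Jx_n,g\r|\le2\d/\kappa$ for all $g\in\D$. Together with the bound on $s_k$ this gives (\ref{test}) with $A=G_X$, $\nu=1$ and $C=2/\kappa$.
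\end{proof}

\section{\bf Divergence}\label{sect4}

We now show that the conditions of Section \ref{sect3} are exact for $\ell_p$-sums. The exponent in the definitions of $B_Z$ and $G_Z$ is that of the sum.

\begin{theorem}\label{thm:main}
Let $Z$ be a Banach space, $1<p<\infty$, $X=\ell_p(Z)$ and $0<\kappa\le1$.
\begin{enumerate}
\item[(i)] Algorithm \ref{alg} with rule \emph{(X)} converges in $X$ if and only if $B_Z$ satisfies (\ref{dini}).
\item[(ii)] Let $Z$ be uniformly smooth. Algorithm \ref{alg} with rule \emph{(D)} converges in $X$ if and only if $G_Z$ satisfies (\ref{dini}).
\end{enumerate}
If the condition fails, there are $\D$ and $f$ for which every step of the corresponding algorithm with $\kappa=1$ exists, the residuals are uniquely determined, and $\inf_n\|x_n\|>0$.
\end{theorem}

Sufficiency follows from Lemma \ref{lem:sum} and Theorems \ref{thm:X} and \ref{thm:D}. A run with $\kappa=1$ is admissible for every $\kappa$, so it remains to prove the last assertion. We first put the failure of (\ref{dini}) into discrete form.

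\begin{lemma}\label{lem:seq}
Suppose that the nonincreasing function $A$ violates (\ref{dini}), and let $c>1$. Then there are numbers $A_i,\omega_i\ge2$, defined for all large $i$, with
\begin{align}\label{seq}
A_i<A(c^{-i}),\qquad A_i\le i^2,\qquad\omega_i\to\infty,\qquad\sum_i\omega_i^2/A_i<\infty .
\end{align}
\end{lemma}

\begin{proof}
By monotonicity $\sum_i1/A(c^{-i})<\infty$. Put $A_i=\min\{A(c^{-i})/2,i^2\}$ and $T_i=\sum_{j\ge i}1/A_j$. Then $T_i\to0$, and $\omega_i=T_i^{-1/4}$ satisfies $\omega_i^2/A_i\le2(\sqrt{T_i}-\sqrt{T_{i+1}})$.
\end{proof}

Both counterexamples use the following setting. We label the coordinates of $X$ by any convenient countable set and fix a unit vector $z_0\in Z$. There is a \emph{main} coordinate for each integer $i\ge1$, and there is one \emph{spare} coordinate. Let $e_i$ and $e_*$ have the entry $z_0$ in the respective coordinate and zeros elsewhere. Define a path of unit vectors by
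$$
m(t)=\frac{(i+1-t)e_i+(t-i)e_{i+1}}{\|(i+1-t)e_i+(t-i)e_{i+1}\|},\qquad i\le t\le i+1 .
$$
The path $m$ is Lipschitz, and $Jm$ is H\"older continuous with exponent $\gamma=\min\{1,p-1\}$. The supports of $m(t)$ and $m(t')$ are disjoint when $|t-t'|\ge2$.

Starting from a large integer $t_0$, we will divide each interval $[i,i+1]$ into steps of equal length $\sigma_i$. This gives a grid $t_0<t_1<\cdots$, and we write $i(n)=\lfloor t_n\rfloor$. Given vectors $v_n$ which vanish in the main and spare coordinates, put
$$
u_n=m(t_n)+v_n,\qquad\theta_n=\frac{\l Ju_{n+1},u_n\r}{\|u_{n+1}\|^p},\qquad h_n=u_n-\theta_nu_{n+1}.
$$
Then $\|u_n\|\ge1$ and $\l Ju_{n+1},h_n\r=0$. The main part of $h_n$ is nonzero, because $m(t_n)$ and $m(t_{n+1})$ are linearly independent. With $c_{n,k}:=\l Ju_n,u_k-u_{k+1}\r$ we have
\begin{align}\label{corr}
\l Ju_n,h_k\r=c_{n,k}+(1-\theta_k)\l Ju_n,u_{k+1}\r,\qquad1-\theta_k=-\frac{c_{k+1,k}}{\|u_{k+1}\|^p}.
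\end{align}
The \emph{score} of a vector $h\ne0$ at $u_n$ means $\Delta(u_n;h)$ for rule (X) and $|\l Ju_n,h\r|/\|h\|$ for rule (D).

\begin{lemma}\label{lem:red}
Fix one of the two rules and suppose that
\begin{enumerate}
\item[(a)] $v_n\to0$, and each coordinate lies in the support of only finitely many $v_n$;
\item[(b)] $\sum_nD(u_n,u_{n+1})<\infty$;
\item[(c)] for all large $n$, the score of $h_n$ at $u_n$ strictly exceeds the supremum over $k\ne n$ of the scores of $h_k$ at $u_n$.
\end{enumerate}
Then the last assertion of Theorem \ref{thm:main} holds for that rule.
\end{lemma}

\begin{proof}
By Young's inequality,
$$
\l Ju_{n+1},u_n\r=\frac{\|u_n\|^p}{p}+\frac{\|u_{n+1}\|^p}{p'}-D(u_n,u_{n+1})\ge\|u_n\|\|u_{n+1}\|^{p-1}-D(u_n,u_{n+1}).
$$
Since the norms are at least $1$, this gives
\begin{align}\label{ratio}
\theta_n\|u_{n+1}\|/\|u_n\|\ge1-D(u_n,u_{n+1}).
\end{align}
After discarding finitely many terms, we may assume that (c) holds and that $D(u_n,u_{n+1})<1$ for all $n\ge0$. In particular $\theta_n>0$.

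Let $\D$ consist of the normalizations, with both signs, of the following vectors:
\begin{itemize}
\item all $h_n$;
\item all nonzero vectors supported in the spare coordinate;
\item for each other coordinate $j$, all $e_*+z$ with $z$ supported in $j$ and $\|z\|\le\rho_j$.
\end{itemize}
For any $\rho_j>0$ this is a dictionary. Vectors of the second kind have score $0$ at every $u_n$. A vector of the third kind has score $0$ unless $j$ lies in the support of $u_n$, which happens for finitely many $n$. For these $n$ its score tends to $0$ with $\rho_j$, uniformly in $z$; for rule (X) this follows from (\ref{fresh}) with $\ep=1$. We choose $\rho_j$ so that these scores are at most half the score of $h_n$ at $u_n$.

At any positive multiple of $u_n$ the rule with $\kappa=1$ now selects the line spanned by $h_n$. Since $\l Ju_{n+1},h_n\r=0$, the point $u_n-h_n=\theta_nu_{n+1}$ minimizes $F$ on $u_n+\RR h_n$. It is the only minimizer, because the contribution of the main coordinates is strictly convex on this line. Hence $f=u_0$ produces the residuals $x_n=\theta_0\cdots\theta_{n-1}u_n$. By (\ref{ratio}) and (b),
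$$
\|x_n\|\ge\prod_{k\ge0}\big(1-D(u_k,u_{k+1})\big)>0 .\qedhere
$$
\end{proof}

In both constructions, $u_n$ and $h_k$ will have disjoint supports when $|t_n-t_k|>10$, so that the score is $0$. We therefore consider only pairs with $|t_n-t_k|\le10$. The symbols $o$ and $O$ refer to $n\to\infty$, or to $i\to\infty$, and are uniform over these pairs.

For rule (X) the vector $v_n$ has two parts. A \emph{clock} makes $h_n$ better than the directions used at nearby times. \emph{Gates} make each direction cheap when it is used and expensive at the times when it would otherwise compete.

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Suppose that $B_Z$ violates (\ref{dini}).

\emph{Step 1: parameters.} Let $q=\sqrt{p'}>1$ and $\d_i=q^{-i}$. Apply Lemma \ref{lem:seq} with $A=B_Z$ and $c=\sqrt q$. For each large $i$ there are $y,y'$ in the unit ball of $Z$ and $w\in Z$ with
$$
\Phi(y',w/A_i)>\Phi(y,w)+q^{-i/2}.
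$$
We have $\Phi(y,w)\ge\frac2p(\|w\|^p-1)$ and $\Phi(y',w/A_i)\le\frac2p(1+\|w\|/2)^p$. Hence $\|w\|\le2+\|w\|/2$, that is, $\|w\|\le4$. Multiplying the three vectors by a common factor, we obtain $y_i,y_i',w_i$ with
\begin{align}\label{gate}
\Phi(y_i,w_i)\le\d_i=\Phi(y_i',w_i/A_i),\qquad\|y_i\|,\|y_i'\|,\|w_i\|\le4q^{-i/(2p)}.
\end{align}
Fix an integer $M\ge3/\gamma$ and divide $[i,i+1]$ into closed \emph{cells} of length $\tau_i=i^{-M}$. Divide each cell into an even number of steps of length
$$
\sigma_i=(1+o(1))\,\d_iA_i/\omega_i^2 .
$$
This is possible because the right side is exponentially small. By (\ref{seq}),
\begin{align}\label{sigma}
\sigma_i=O(i^2\d_i),\qquad\sum_i\d_i/\sigma_i<\infty,\qquad\d_i=o(\sigma_i).
\end{align}
Let $Q_n$ be the cell containing $[t_n,t_{n+1}]$. The endpoints of the cells have even indices.

\emph{Step 2: the vectors.} Give each cell $Q\subset[i,i+1]$ two coordinates $Q^+$ and $Q^-$. Let $\beta(t)\in X$ have the same entry in both, namely
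$$
y_i\ \mbox{ if }d=0,\qquad y_i'\ \mbox{ if }\tau_i\le d\le3,\qquad0\ \mbox{ if }d\ge4,\qquad\mbox{where }d=\operatorname{dist}(t,Q),
$$
with affine interpolation in $d$ in between. For $|t-i|\le12$ only $O(i^M)$ entries are nonzero. By (\ref{gate}), the norm and the Lipschitz constant of $\beta$ on this range are $O(i^{2M}q^{-i/(2p)})$.

Let $W_Q$ have the entries $\pm w_i/\omega_i$ in $Q^\pm$. Put $\beta_n=\beta(t_n)$ for even $n$ and $\beta_n=\beta(t_n)+W_{Q_n}$ for odd $n$. Then
\begin{align}\label{inc}
\beta_k-\beta_{k+1}=\beta(t_k)-\beta(t_{k+1})\pm W_{Q_k}.
\end{align}
Finally give each $n$ a clock coordinate, let $e_n'$ have the entry $z_0$ there, and set
$$
\ep_n=\d_{i(n)},\qquad v_n=\beta_n+\ep_n^{1/p}e_n' .
$$
Condition (a) of Lemma \ref{lem:red} holds, and so does the disjointness of supports for $|t_n-t_k|>10$.

\emph{Step 3: correlations.} From now on $i=i(k)$. Thus $\ep_k=\d_i$, and $\ep_n$, $\ep_{n+1}$ are comparable to $\d_i$. We claim that
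\begin{align}\label{gatecorr}
\l J\beta_n,\beta_k-\beta_{k+1}\r=o(\d_i).
\end{align}
In (\ref{inc}) we have $\|\beta(t_k)-\beta(t_{k+1})\|=o(\d_i)$, by (\ref{sigma}) and the Lipschitz bound. The term $\l J\beta_n,W_{Q_k}\r$ vanishes if $\beta_n$ has equal entries in $Q_k^\pm$. Otherwise $n$ is odd, $Q_n=Q_k$, and the term equals
$$
\omega_i^{-1}\l J(y_i+w_i/\omega_i)-J(y_i-w_i/\omega_i),w_i\r .
$$
This pairing is a subgradient of $s\mapsto\Phi(y_i,sw_i)$ at $s=1/\omega_i\le1/2$, so it lies in $[0,2\d_i]$ by (\ref{gate}). This proves (\ref{gatecorr}).

Next let $\mu_{n,k}=\l Jm(t_n),m(t_k)-m(t_{k+1})\r$. Since $m$ has constant norm, $\mu_{k+1,k}\le0\le\mu_{k,k}$. Comparing $\mu_{n,k}$ with these two numbers by the H\"older continuity of $Jm$, we get
$$
|\mu_{n,k}|\le C\sigma_i(|t_n-t_k|+\sigma_i)^\gamma .
$$
Thus $\mu_{n,k}=O(\sigma_i)$ in all cases. If $\operatorname{dist}(t_n,Q_k)\le\tau_i$, then $\mu_{n,k}=O(\sigma_ii^{-3})=o(\d_i)$. Adding the clock coordinates, we obtain
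\begin{align}\label{cnk}
c_{n,k}=\mu_{n,k}+\ep_n\big(\mathbf 1_{\{k=n\}}-\mathbf 1_{\{k=n-1\}}\big)+o(\d_i).
\end{align}

In particular $D(u_k,u_{k+1})\le c_{k,k}-c_{k+1,k}=O(\ep_k)$. Since $\sum_k\ep_k=\sum_i\d_i/\sigma_i<\infty$, condition (b) holds. By (\ref{corr}) and $\|u_k\|\to1$ we also have
\begin{align}\label{theta}
1-\theta_k=(1+o(1))\ep_{k+1}.
\end{align}
Because $\ep_n\ge\ep_{n+1}$, convexity and (\ref{gatecorr}) give
$$
F(u_n)-F(u_{n+1})\ge\l J\beta_{n+1},\beta_n-\beta_{n+1}\r=o(\ep_n).
$$
Therefore
\begin{align}\label{win}
\Delta(u_n;h_n)=F(u_n)-F(u_{n+1})+(1-\theta_n^p)F(u_{n+1})\ge(1-o(1))\ep_{n+1}.
\end{align}

\emph{Step 4: competitors.} The score of $h_{n-1}$ at $u_n$ is $0$. Let $k\notin\{n-1,n\}$ and $d=\operatorname{dist}(t_n,Q_k)$. The $k$-th clock coordinate allows us to use (\ref{fresh}) with $\ep=\d_i$. There are three cases.

\emph{Case $d\le\tau_i$.} By (\ref{corr}), (\ref{cnk}) and (\ref{theta}) we have $|\l Ju_n,h_k\r|\le(1+o(1))\d_i$. For large $n$ we have $|t_k-t_{n+1}|<1$, so $\d_i\le q\ep_{n+1}$. Since $p'=q^2$, (\ref{fresh}) gives
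$$
\Delta(u_n;h_k)\le(q^{-1}+o(1))\ep_{n+1}.
$$

\emph{Case $d>3$.} The support of $m(t_n)$ is disjoint from those of $m(t_k)$ and $m(t_{k+1})$. Hence $\mu_{n,k}=0$ and $\l Ju_n,u_{k+1}\r=o(1)$. It follows that $\l Ju_n,h_k\r=o(\d_i)$, and (\ref{fresh}) gives $\Delta(u_n;h_k)=o(\d_i)$.

\emph{Case $\tau_i<d\le3$.} Here $\l Ju_n,h_k\r=O(\sigma_i)$. With $\bar s=2\omega_i/A_i=o(1)$ we have
\begin{align}\label{small}
\bar s\,|\l Ju_n,h_k\r|=O(\d_i/\omega_i)=o(\d_i).
\end{align}
Both entries of $u_n$ in $Q_k^\pm$ equal $y_i'$. The entries of $h_k$ there are $(1-\theta_k)y_i\pm\zeta w_i/\omega_i$, where $\zeta\in\{1,-\theta_k\}$. For $|s|=\bar s$, the entries of $u_n-sh_k$ there are thus $y_i'+v\mp z$, with
$$
v=-s(1-\theta_k)y_i,\qquad z=s\zeta w_i/\omega_i .
$$
We have $\|v\|=o(\d_i)$, and $|s\zeta|/\omega_i\ge1/A_i$ for large $n$. For large $n$ all the points involved lie in the unit ball, on which $F$ is $1$-Lipschitz. Keeping only these two coordinates and using (\ref{gate}), we find
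$$
D(u_n-sh_k,u_n)\ge\Phi(y_i',z)-4\|v\|\ge(1-o(1))\d_i .
$$
Together with (\ref{small}), this shows that $F(u_n\pm\bar sh_k)>F(u_n)$ for large $n$. By convexity, the line search along $h_k$ has its minimizer in $[-\bar s,\bar s]$. Then (\ref{gain}) and (\ref{small}) give $\Delta(u_n;h_k)=o(\d_i)$.

Since $q>1$, comparison of the three cases with (\ref{win}) proves condition (c), and Lemma \ref{lem:red} applies.
\end{proof}

For rule (D) we use segments on which $F$ is almost affine except near one end. Leaving that end in one step gives a large score at a small cost, and returning in many steps is cheap. We run many copies of this cycle in parallel. A finite probability space indexes the copies; the example itself is deterministic.

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Suppose that $G_Z$ violates (\ref{dini}), and apply Lemma \ref{lem:seq} with $A=G_Z$ and $c=2$.

\emph{Step 1: one group of coordinates.} Fix a large $i$. There are $a,b$ in the unit ball of $Z$ such that, with $w=a-b$,
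$$
H:=\l Ja-Jb,w\r>A_iD(a,b)+2^{-i}\|w\| .
$$
Put $N=\lceil A_i/\omega_i\rceil$. Then $N\to\infty$, $N=o(A_i)$ and $N\le i^2$. The function $\varphi(s)=D(b+sw,b)$ is convex and differentiable, with $\varphi(0)=\varphi'(0)=0$, $\varphi'(1)=H$ and $\varphi(1)<H/A_i$. Hence
\begin{align}\label{flat}
0\le\varphi'(s)\le N\varphi(1)=o(H)\qquad\mbox{for }0\le s\le1-1/N .
\end{align}

Let $\xi_0,\xi_1,\ldots$ be independent $\{0,1\}$-valued variables with mean $1/N$, and put
$$
\zeta_j=\max_{0\le l<N}(1-l/N)\,\xi_{j+l},\qquad\eta_j=\zeta_j-\zeta_{j+1},\qquad Y_j=b+\zeta_jw .
$$
The sequence $(\zeta_j)$ is stationary, so $\EE\eta_j=0$. It takes values in $\{0,1/N,\ldots,1\}$, and each nonzero value has probability at most $1/N$. Thus $\EE\zeta_j\le3/4$.

If $\xi_j=1$ then $\zeta_j=1$, and otherwise $\zeta_j=(\zeta_{j+1}-1/N)_+<1$. Consequently $-1/N\le\eta_j\le\xi_j$. Since $\xi_j$ is independent of $\zeta_{j+1}$ and of the other $\xi_l$,
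$$
\EE|\eta_l|\le\frac2N,\qquad\EE[\xi_j\eta_j]=\frac{1-\EE\zeta_0}{N}\ge\frac1{4N},\qquad\EE[\xi_j|\eta_l|]\le\frac2{N^2}\quad(l\ne j).
$$

We regard the $Y_j$ as elements of the $Z$-valued $L_p$ space over the underlying probability space. Put $\alpha_i=H\,\EE[\xi_0\eta_0]\ge H/(4N)$. By (\ref{flat}), $\varphi'(\zeta_j)=H\xi_j+o(H)$ uniformly. Using $\EE\eta_l=0$, we obtain
\begin{align}\label{Y1}
\l JY_j,Y_l-Y_{l+1}\r=\EE[\varphi'(\zeta_j)\eta_l]=\alpha_i\big(\mathbf 1_{\{j=l\}}+o(1)\big)
\end{align}
uniformly in $j$ and $l$. Since $\|Y_l\|=\|Y_{l+1}\|$, we also have
\begin{align}\label{Y2}
D(Y_l,Y_{l+1})=-\EE[\varphi'(\zeta_{l+1})\eta_l]\le\frac1{N^2}\sum_{j=1}^N\varphi'\Big(\frac jN\Big)\le\frac{H+N\varphi(1)}{N^2}\le\frac{8\alpha_i}N .
\end{align}

The number $\lambda_i=\|Y_l-Y_{l+1}\|$ does not depend on $l$, and $0<\lambda_i\le\|w\|$. Therefore $\alpha_i/\lambda_i\ge2^{-i}/(4i^2)$. Multiplying all $Y_j$ by $\rho>0$ multiplies $\alpha_i$ by $\rho^p$ and $\lambda_i$ by $\rho$, and preserves the estimates (\ref{Y1}) and (\ref{Y2}) in terms of $\alpha_i$. With a factor $\rho=o(1)$ we can thus arrange that
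\begin{align}\label{Y3}
\alpha_i/\lambda_i=4^{-i},\qquad\|Y_j\|=o(1).
\end{align}

\emph{Step 2: the vectors.} Let $L_i=\lceil\omega_i/\alpha_i\rceil$ and $\sigma_i=1/L_i$. Then $\sigma_i=o(\alpha_i)$ and $\alpha_i=o(4^{-i})$. The vectors $Y_0,\ldots,Y_{L_i}$ depend on finitely many $\xi_j$. They therefore lie in a space isometric to a finite $\ell_p$-sum of copies of $Z$, which we place in its own group of coordinates of $X$. In this group define
$$
V_i(t)=\begin{cases}(1+t-i)_+\,Y_0,&t<i,\\ Y_j,&t=i+j\sigma_i,\ 0\le j\le L_i,\\ (i+2-t)_+\,Y_{L_i},&t>i+1,\end{cases}
$$
and put $v_n=\sum_iV_i(t_n)$. Condition (a) of Lemma \ref{lem:red} holds, and so does the disjointness of supports for $|t_n-t_k|>10$.

Write $t_k=i+l\sigma_i$ with $0\le l<L_i$. In group $i$ the increment $u_k-u_{k+1}$ equals $Y_l-Y_{l+1}$. The rest of the increment comes from $m$ and from the rescaling of fixed vectors in groups $i\pm1$. It has norm $O(\sigma_i)$ and contributes $O(\sigma_i^{1+\gamma})$ to $D(u_k,u_{k+1})$. By (\ref{Y2}),
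$$
\sum_{k:\,i(k)=i}D(u_k,u_{k+1})=O\big(\omega_i^2/A_i+\sigma_i^\gamma\big),
$$
which proves condition (b).

\emph{Step 3: scores.} The component of $u_n$ in group $i$ has the form $\chi Y_j$, where $\chi\in[0,1]$ and $j$ are given by the definition of $V_i(t_n)$. By (\ref{Y1}) and $\sigma_i=o(\alpha_i)$,
$$
c_{n,k}=\alpha_i\big(\chi^{p-1}\mathbf 1_{\{j=l\}}+o(1)\big).
$$
In particular $c_{k+1,k}=o(\alpha_i)$. Hence $1-\theta_k=o(\alpha_i)$ and $\|h_k\|=(1+o(1))\lambda_i$. By (\ref{corr}) and (\ref{Y3}), the score of $h_k$ at $u_n$ is
$$
4^{-i(k)}\big(\chi^{p-1}\mathbf 1_{\{j=l\}}+o(1)\big).
$$
For $k=n$ this is $(1+o(1))4^{-i(n)}$. For $k\ne n$, the equality $j=l$ is possible only if $l=0$ and $t_n<i(k)$, and then $i(k)\ge i(n)+1$. Since $|i(k)-i(n)|\le11$, all scores with $k\ne n$ are at most $(\frac14+o(1))4^{-i(n)}$. This proves condition (c), and Lemma \ref{lem:red} applies.
\end{proof}

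\section{\bf Examples}\label{sect5}

We now evaluate the criteria in concrete spaces. The first two examples settle the two questions from the introduction. The third exhibits the logarithmic threshold in (\ref{dini}).

\begin{example}
\emph{Let $1<p<\infty$ and $p\ne2$. In $\ell_p$, and in every infinite-dimensional space $L_p(\mu)$, there are a dictionary and a target for which the $X$-greedy residuals are uniquely determined and do not tend to $0$.}

Take $Z=\RR$. Then $\Phi(0,w)=2|w|^p/p$, and $\Phi(1,w)=(p-1+o(1))w^2$ as $w\to0$. In (\ref{defB}) use $(y,y',w)=(0,1,\d^{1/p})$ if $p>2$, and $(y,y',w)=(1,0,\d^{1/2})$ if $p<2$. In both cases
$$
B_\RR(\d)\ge c\,\d^{-|1/2-1/p|}
$$
for small $\d$ and some $c>0$. So (\ref{dini}) fails, and Theorem \ref{thm:main} gives the claim for $\ell_p$.

In $L_p(\mu)$, a sequence of disjointly supported unit vectors spans an isometric copy of $\ell_p$, which is the range of a projection $P$ of norm one. Place the example in this copy and add all unit vectors of $\ker P$ to the dictionary. For such a vector $g$ we have $\|x_n-sg\|\ge\|P(x_n-sg)\|=\|x_n\|$, so $g$ is never selected.

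The same argument works in every space containing an isometric copy of $\ell_p$ which is the range of a norm one projection, such as the Schatten class $S_p$. By \cite{GK2003}, the dual greedy algorithm does converge in $L_p$. Thus the rule which is optimal for each single step is the one that fails.
\end{example}

For the remaining examples let $p=2$, and let $|\cdot|$ denote the Euclidean norm. For $0<\ell\le1/4$ let $N_\ell$ be the norm on $\RR^2$ whose unit ball is the sum of the unit disc and the segment $[-\ell,\ell]\times\{0\}$. For $0<\ep\le1$ let $Z_{\ell,\ep}$ be $\RR^2$ with the norm
$$
\|z\|^2=N_\ell(z)^2+\ep|z|^2 .
$$
In this space
\begin{align}\label{plane}
\max\left\{\ep|w|^2,\ |w|^2-2\ell(|y|^2+|w|^2)\right\}\le\Phi(y,w)\le11|w|^2 .
\end{align}
The lower bound follows from the convexity of $N_\ell^2$ and from $(1-2\ell)|z|^2\le N_\ell(z)^2\le|z|^2$.

For the upper bound we may assume $N_\ell(y)=1$. Then $y$ is the sum of a point of the segment and an outer unit normal $\mathbf n$, and $y\cdot\mathbf n\ge1$. Write $w=sy+k$ with $k\perp\mathbf n$, so that $|s|\le|w|$ and $|k|\le3|w|$. The definition of the unit ball gives $N_\ell(ty+k)^2\le t^2+|k|^2$ for all real $t$. Taking $t=1\pm s$, we get $\Phi(y,w)\le s^2+|k|^2+\ep|w|^2\le11|w|^2$.

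\begin{example}
\emph{There is an equivalent norm on $\ell_2$, with modulus of smoothness of power type $2$ and modulus of convexity of power type $6$, for which the dual greedy algorithm does not converge.}

Let $Z$ be the $\ell_2$-sum of the spaces $Z_{\ell,\ell^2}$ with $\ell=2^{-j}$, $j\ge j_0\ge2$, and let $X=\ell_2(Z)$. The norm of $X$ is equivalent to the Euclidean one, with constants tending to $1$ as $j_0\to\infty$. The upper bound in (\ref{plane}) passes to the sum and gives smoothness of power type $2$.

Put $R^2=|y|^2+|w|^2$. Distinguishing whether or not $4\ell R^2\le|w|^2$, we obtain from (\ref{plane}) that
$$
|w|^2\le\big(16\,\Phi(y,w)\big)^{1/3}R^{4/3}
$$
in each summand. By H\"older's inequality the same holds in $X$, which gives convexity of power type $6$.

To estimate $G_Z$, let $\psi(s)=N_\ell(s,1)^2/2$. Then $\psi=1/2$ on $[-\ell,\ell]$. For $s>\ell$ the number $\rho=N_\ell(s,1)$ satisfies $\rho^2=1+(s-\ell\rho)^2$. As $\ell\to0$ we therefore have $\psi(\ell+\ell^2)-\frac12=(\frac12+o(1))\ell^4$, and by convexity $\psi'(\ell+\ell^2)\ge(\frac12+o(1))\ell^2$. For $a=(\ell+\ell^2,1)$ and $b=(0,1)$ this yields
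$$
D(a,b)=(1+o(1))\ell^4,\quad\l Ja-Jb,a-b\r\ge(\tfrac12+o(1))\ell^3,\quad\|a-b\|=(1+o(1))\ell .
$$
Applying (\ref{defG}) to $a/2$ and $b/2$ with $\d=\ell^2/8$, we get $G_Z(\ell^2/8)\ge1/(5\ell)$ for small $\ell=2^{-j}$. By monotonicity $G_Z(\d)\ge c\,\d^{-1/2}$ for small $\d$, and Theorem \ref{thm:main} (ii) applies.
\end{example}

\begin{example}
For $\alpha>0$ let $Z$ be the $\ell_2$-sum of the spaces $Z_{\ell,\ep}$ with $\ell=2^{-j}$, $\ep=j^{-2\alpha}$, $j\ge2$. \emph{The $X$-greedy algorithm converges in $\ell_2(Z)$ if and only if $\alpha\le1$.}

By Theorem \ref{thm:main} (i) it suffices to show that $B_Z(\d)$ is comparable to $\log^\alpha(1/\d)$ for small $\d$. Consider one summand and $\|y\|\le1$. If $\ell\le\d$, then (\ref{plane}) gives $|w|^2\le8(\Phi(y,w)+\d)$, so (\ref{defB}) holds with $B^2=88$. If $\ell>\d$, then $j<\log_2(1/\d)$, and (\ref{defB}) holds with $B^2=11/\ep=11j^{2\alpha}$. Lemma \ref{lem:sum} gives the upper bound.

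For the lower bound take $y=(0,\frac12)$, $y'=0$ and $w=(\ell/2,0)$. Then $\Phi(y,w)=\ep\ell^2/4$ and $\Phi(y',w/B)\ge\ell^2/(8B^2)$. With $\d=\ep\ell^2$ we obtain $B_Z(j^{-2\alpha}4^{-j})\ge j^\alpha/4$, and the monotonicity of $B_Z$ finishes the argument.
\end{example}

\begin{thebibliography}{99}

\bibitem{C1990} I. Cioranescu, {\it Geometry of Banach Spaces, Duality Mappings and Nonlinear Problems}, Kluwer, 1990.

\bibitem{DKSTW2008} S. J. Dilworth, D. Kutzarova, K. L. Shuman, V. N. Temlyakov and P. Wojtaszczyk, {\it Weak convergence of greedy algorithms in Banach spaces}, J. Fourier Anal. Appl., 14 (2008), 609--628.

\bibitem{DOSZ2010} S. J. Dilworth, E. Odell, Th. Schlumprecht and A. Zs\'ak, {\it On the convergence of greedy algorithms for initial segments of the Haar basis}, Math. Proc. Cambridge Philos. Soc., 148 (2010), 519--529.

\bibitem{GK2003} M. Ganichev and N. J. Kalton, {\it Convergence of the weak dual greedy algorithm in $L_p$-spaces}, J. Approx. Theory, 124 (2003), 89--95.

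\bibitem{GK2009} M. Ganichev and N. J. Kalton, {\it Convergence of the dual greedy algorithm in Banach spaces}, New York J. Math., 15 (2009), 73--95.

\bibitem{HNS1995} M. Hanke, A. Neubauer and O. Scherzer, {\it A convergence analysis of the Landweber iteration for nonlinear ill-posed problems}, Numer. Math., 72 (1995), 21--37.

\bibitem{H2004} H. S. Hundal, {\it An alternating projection that does not converge in norm}, Nonlinear Anal., 57 (2004), 35--61.

\bibitem{JLZ2023} Q. Jin, X. Lu and L. Zhang, {\it Stochastic mirror descent method for linear ill-posed problems in Banach spaces}, Inverse Problems, 39 (2023); arXiv:2207.06584.

\bibitem{J1987} L. K. Jones, {\it On a conjecture of Huber concerning the convergence of projection pursuit regression}, Ann. Statist., 15 (1987), 880--882.

\bibitem{KM2014} E. Kopeck\'a and V. M\"uller, {\it A product of three projections}, Studia Math., 223 (2014), 175--186.

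\bibitem{L2003} E. D. Livshits, {\it Convergence of greedy algorithms in Banach spaces}, Math. Notes, 73 (2003), 342--358.

\bibitem{LT2003} E. D. Livshitz and V. N. Temlyakov, {\it Two lower estimates in greedy approximation}, Constr. Approx., 19 (2003), 509--523.

\bibitem{MZ1993} S. Mallat and Z. Zhang, {\it Matching pursuits with time-frequency dictionaries}, IEEE Trans. Signal Process., 41 (1993), 3397--3415.

\bibitem{T2003} V. N. Temlyakov, {\it Nonlinear methods of approximation}, Found. Comput. Math., 3 (2003), 33--107.

\bibitem{T2011} V. N. Temlyakov, {\it Greedy Approximation}, Cambridge University Press, 2011.

\bibitem{ZY2005} T. Zhang and B. Yu, {\it Boosting with early stopping: convergence and consistency}, Ann. Statist., 33 (2005), 1538--1579.

\end{thebibliography}

\end{document}
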